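\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newenvironment{defi}{\medskip\noindent{\sc Definition}. }{\medskip}
\newenvironment{remks}{\medskip\noindent{\sc Remarks}. }{\medskip}
\newenvironment{ques}{\medskip\noindent{\sc Question}. }{\medskip}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\T{\mathbb{T}}
\def\A{\mathbb{A}}
\def\ca{\mathcal{A}}
\def\cb{\mathcal{B}}
\def\cg{\mathcal{G}}
\def\ch{\mathcal{H}}
\def\cl{\mathcal{L}}
\def\cm{\mathcal{M}}
\def\cx{\mathcal{X}}
\def\bV{\mathbf{V}}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Generic Aubry-Mather sets]{All the Aubry-Mather Cantor sets of a generic twist map are Sturmian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
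We prove that a generic conservative twist map of the annulus has the following two properties, simultaneously for all irrational rotation numbers. The set of minimizing orbits is either an invariant curve with minimal dynamics or a Cantor set with exactly one orbit of gaps, conjugate to the Sturmian shift. It is uniformly hyperbolic, and contained in a horseshoe, as soon as its Lyapunov exponent is positive. This holds in class $C^k$ for $2\le k\le\infty$, in the analytic class, and for almost every added potential. In particular the Aubry-Mather set of a generic map depends continuously on the rotation number at every irrational number.
\end{abstract}

\maketitle

\section{Introduction and Main Results.}

A conservative twist map has an Aubry-Mather set for every rotation number \cite{ALD83,Mat82}. It is much harder to say what \emph{all} these sets look like for one and the same map. There are uncountably many of them, and a perturbation that simplifies one may complicate its neighbours.

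The simplest model for an Aubry-Mather Cantor set is a Denjoy minimal set with one orbit of gaps, lying in a hyperbolic horseshoe. Arnaud showed in \cite{Arn20} that every horseshoe contains, for an iterate of the map, a continuous family of such Denjoy sub-systems. She also raised the inverse problem: do the Aubry-Mather sets fit this model? Two kinds of exceptions are known.
\begin{itemize}
\item The set may have several orbits of gaps \cite{BM93}, or its gaps may contain other minimizing orbits. The gaps may even be filled by an invariant curve with Denjoy dynamics. Herman built such curves for $C^{3-\varepsilon}$ maps \cite{Her83}, and Wang recently for $C^\infty$ maps \cite{Wan26a}. As observed in \cite{Arn20}, a set with infinitely many orbits of gaps lies in no horseshoe.
\item The set may have a positive Lyapunov exponent without being uniformly hyperbolic. Arnaud asked in \cite{Arn10} whether this happens, and Wang gave examples for $C^1$ maps \cite{Wan26b}.
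\end{itemize}
For a generic map, Le Calvez proved uniform hyperbolicity for an open and dense set of rotation numbers \cite{LeC88}, and Arnaud placed the corresponding sets in horseshoes \cite{Arn20}. These results come from the neighbourhoods of the rational numbers and say nothing about the other rotation numbers. The theorem of Bernard and Contreras \cite{BC08} does cover all cohomology classes. It bounds the number of ergodic minimizing measures, and for an irrational rotation number this number is always one.

We prove that, for a generic map, neither kind of exception occurs at any rotation number.

\begin{defi}
A \emph{generating function} is a $C^3$ function $h:\R^2\to\R$ such that $h(x+1,x'+1)=h(x,x')$ and $\partial_1\partial_2h\le-\kappa$ for some $\kappa>0$. It defines a $C^2$ exact symplectic twist map $f$ of $\A=\T\times\R$, whose lift sends $(x,-\partial_1h(x,x'))$ to $(x',\partial_2h(x,x'))$. For $V\in C^3(\T)$, we write $h+V$ for the generating function $h(x,x')+V(x)$.
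\end{defi}

We denote by $\ca_\alpha$ the union of \emph{all} the minimizing orbits with rotation number $\alpha$. When $\alpha$ is irrational, $\ca_\alpha$ carries a unique invariant probability, whose Lyapunov exponents we denote by $\pm\lambda(\alpha)$, with $\lambda(\alpha)\ge0$.

\begin{defi}
The generating function $h$ is \emph{regular} if the following holds for \emph{every} irrational $\alpha$.
\begin{itemize}
\item[(S)] Either $\ca_\alpha$ is an invariant curve on which $f$ is conjugate to a rotation, or $\ca_\alpha$ is a Cantor set on which $f$ is minimal and which has exactly one orbit of gaps.
\item[(H)] If $\lambda(\alpha)>0$, then $\ca_\alpha$ is uniformly hyperbolic.
\end{itemize}
\end{defi}

In the second case of (S), $f_{|\ca_\alpha}$ is conjugate to the Sturmian shift of slope $\alpha$ (see Section \ref{Scor}). This is the Denjoy sub-system that is embedded in horseshoes in \cite{Arn20}.

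\begin{theorem}\label{Tae}
Let $h$ be any generating function and let $\varepsilon_n>0$ satisfy $\sum n^3\varepsilon_n<\infty$. Let
\begin{equation}\label{Erandom}
V(x)=\sum_{n\ge1}\big(\gamma_n\cos2\pi nx+\gamma'_n\sin2\pi nx\big),
\end{equation}
where the $\gamma_n,\gamma_n'$ are independent and uniformly distributed in $[-\varepsilon_n,\varepsilon_n]$. Then $h+V$ is almost surely regular.
\end{theorem}

\begin{theorem}\label{Tgen}
The regular generating functions contain a dense $G_\delta$ subset of each of the following spaces:
\begin{itemize}
\item the space of $C^{k+1}$ generating functions with a given $\kappa$, endowed with the compact-open $C^{k+1}$ topology, for $2\le k\le\infty$;
\item the space $h+B$, where $h$ is any generating function and $B$ is any Banach space that embeds continuously in $C^3(\T)$ and contains the trigonometric polynomials, for example the real-analytic potentials that are holomorphic and bounded on a given strip.
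\end{itemize}
\end{theorem}

\begin{remks}
\begin{itemize}
\item The $\varepsilon_n$ may decrease as fast as we wish. So Theorem \ref{Tae} applies to arbitrarily small entire perturbations of the standard map, at any value of its parameter. It says nothing about the standard family itself.
\item By (S), Denjoy's theorem holds on all the irrational invariant curves of a generic twist map, and every minimizing orbit with an irrational rotation number is recurrent.
\item By (S) again, the Aubry-Mather Cantor sets of a generic map are expansive, and their rotation number determines them up to conjugacy.
\end{itemize}
\end{remks}

In general $\ca_\alpha$ does not depend continuously on $\alpha$. For this reason it was left open in \cite{Arn20} whether the Aubry-Mather sets can be interpolated by a continuous family of curves. For regular maps the difficulty disappears.

\begin{cor}\label{Ccont}
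If $h$ is regular, then $\alpha\mapsto\ca_\alpha$ is continuous for the Hausdorff distance at every irrational number. The graph that linearly interpolates $\ca_\alpha$ depends continuously on $\alpha\in\R\setminus\mathbb Q$ for the uniform distance.
\end{cor}

As in \cite{Arn20}, a \emph{horseshoe} is an invariant set on which $f$ is conjugate to a non-trivial transitive subshift of finite type. Fathi asked whether every Aubry-Mather Cantor set is contained in one (see \cite{Arn20}).

\begin{cor}\label{Chs}
Let $h$ be regular and let $\alpha$ be an irrational number such that $\ca_\alpha$ is not a curve. There is a decreasing sequence of compact invariant sets $\ch_N$, with intersection $\ca_\alpha$, and there are semi-conjugacies $\iota_N$ from $\ch_N$ onto non-trivial transitive subshifts of finite type, such that
\begin{itemize}
\item every point of $\ca_\alpha$ is alone in its fibre, and the largest diameter of a fibre of $\iota_N$ tends to $0$;
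\item if $\lambda(\alpha)>0$ and $N$ is large, then $\iota_N$ is a conjugacy and $\ch_N$ is a hyperbolic horseshoe.
\end{itemize}
\end{cor}

All these statements come from one quantitative condition. It says that the periodic configurations that almost minimize the action cannot be spread out too much.

\begin{defi}
For $P\in\Z$ and $Q\ge1$, let $\cx_{P,Q}$ be the set of real sequences $z$ such that $z_{k+Q}=z_k+P$. Let $W(z)=\sum_{k=0}^{Q-1}h(z_k,z_{k+1})$. The \emph{excess} of $z$ is $W(z)-\min_{\cx_{P,Q}}W$. For $\bV:\T\to\R^d$, we put $S_\bV(z)=\sum_{k=0}^{Q-1}\bV(z_k)$ and
$$Z_\bV(P,Q,E)=\text{convex hull of }\{S_\bV(z);\ z\in\cx_{P,Q}\text{ has excess at most }E\}.$$
We say that $h$ is \emph{tame} if the following holds for $d\in\{1,2\}$, for every $\bV:\T\to\R^d$ whose components are trigonometric polynomials with rational coefficients, and for every $R\in\N$. There is a constant $C$ such that
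\begin{equation}\label{Etame}
\vol Z_\bV(P,Q,E)\le C\,Q^{1+\frac d2+\frac1{100}}\,E^{\frac d2-\frac1{100}}
\qquad\text{for } |P|\le RQ\text{ and }0<E\le1 .
\end{equation}
\end{defi}

\begin{proposition}\label{Ptame}
In the setting of Theorem \ref{Tae}, $h+V$ is almost surely tame.
\end{proposition}

\begin{theorem}\label{Ttame}
Every tame generating function satisfies {\rm(S)} and {\rm(H)}.
\end{theorem}

Theorem \ref{Tae} follows from these two statements. Condition \eqref{Etame} involves only rational rotation numbers, and this is what allows us to treat all the irrational ones together.

\begin{remks}
\begin{itemize}
\item The use of the concavity of the minimal action with respect to the potential goes back to Ma\~n\'e \cite{Man96} and to \cite{BC08}. Lemma \ref{Lvol} is a quantitative form of this idea. It plays the role that the Wegner estimate plays for random Schr\"odinger operators.
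\item Lemma \ref{Lramp} uses the classical ground state representation of a Jacobi form. A related averaging of the Jacobi forms of two ordered orbits appears in \cite{Wan26b}.
\item The sets $\ch_N$ are built by constrained minimization, in the spirit of Mather \cite{Mat85} and Forni \cite{For96}.
\end{itemize}
\end{remks}

We fall short of proving that all the Aubry-Mather Cantor sets of a generic map are uniformly hyperbolic. Cantor sets with zero exponent are not excluded. For them, Corollary \ref{Chs} answers Fathi's question only up to arbitrarily small fibres.

\begin{ques}
Does a generic twist map satisfy $\lambda(\alpha)>0$ for every irrational $\alpha$ such that $\ca_\alpha$ is not a curve?
\end{ques}

By (H), a positive answer is all that is missing for a complete generic solution of the inverse problem for Aubry-Mather sets. Smooth examples with zero exponent exist \cite{Wan26b}.

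\subsection{Notations}
A \emph{configuration} is a real sequence $x=(x_k)_{k\in\Z}$. Its \emph{translates} are the $\tau_{i,j}x=(x_{k+i}+j)_k$ for $i,j\in\Z$. It is \emph{minimal} if each of its finite segments minimizes $\sum h(x_k,x_{k+1})$ among the segments with the same ends. We denote by $\cm_\alpha$ the set of minimal configurations with rotation number $\alpha$; these are the projections of the orbits in the lift of $\ca_\alpha$. The \emph{Jacobi operator} along $x$ is
$$(H_xv)_k=a_kv_k-b_kv_{k+1}-b_{k-1}v_{k-1},$$
where $a_k=\partial_1^2h(x_k,x_{k+1})+\partial_2^2h(x_{k-1},x_k)$ and $b_k=-\partial_1\partial_2h(x_k,x_{k+1})\ge\kappa$. The solutions of $H_xv=0$ are the \emph{Jacobi fields}. Along an orbit, they are the horizontal components of the orbits of $Df$.

We use the following classical facts; see \cite{Ban88,MF94} for the first three.
\begin{itemize}
\item[(F1)] If $x\in\cm_\alpha$, then $|x_k-x_0-k\alpha|\le1$. Minimality and rotation numbers pass to the limit, also when $h$ varies. If $x\le y$ are minimal and distinct, then $x_k<y_k$ for all $k$.
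\item[(F2)] Let $\alpha$ be irrational. Then $\cm_\alpha$ is totally ordered, and $\ca_\alpha$ is a Lipschitz graph over a closed subset of $\T$, with a constant that is locally bounded in $\alpha$. There is a continuous non-decreasing $\varphi:\R\to\R$ with $\varphi(x+1)=\varphi(x)+1$ such that $\varphi(x_k)=\varphi(x_0)+k\alpha$ for $x\in\cm_\alpha$. It sends the invariant probability to the Lebesgue measure. Either $\varphi$ is a homeomorphism and $\ca_\alpha$ is a curve, or the recurrent configurations project onto a Cantor set, whose gaps are the maximal open intervals where $\varphi$ is constant. Two elements of $\cm_\alpha$ with the same $\varphi(x_0)$ are asymptotic at both ends.
\item[(F3)] Let $p/q$ be irreducible. The periodic elements of $\cm_{p/q}$ are the minimizers of $W$ on $\cx_{p,q}$, and the translates $\tau_{i,j}z$ of such a $z$ are ordered like the integers $ip+jq$. The set $\cm_{p/q}$ is the union of the two totally ordered sets $\cm^+_{p/q}=\{x;\ \tau_{q,-p}x\ge x\}$ and $\cm^-_{p/q}=\{x;\ \tau_{q,-p}x\le x\}$. Their non-periodic elements are heteroclinic between two neighbouring periodic ones, upwards for $\cm^+_{p/q}$ and downwards for $\cm^-_{p/q}$. Both kinds exist between any two neighbours.
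\item[(F4)] The set $\ca_\alpha$ is uniformly hyperbolic if and only if no $x\in\cm_\alpha$ has a non-zero bounded Jacobi field \cite{Yoc04}.
\end{itemize}

A \emph{calibration} is a non-negative function of the form
$$\cl(x,x')=h(x,x')-c_1(x'-x)-c_2+u(x)-u(x'),$$
with $u$ Lipschitz and $1$-periodic. A configuration $x$ is \emph{calibrated} if $\cl(x_k,x_{k+1})=0$ for all $k$; it is then minimal. For $\alpha$ irrational, a single $\cl$ calibrates all of $\cm_\alpha$ (Lemma \ref{Lcal} in the Appendix). The \emph{cost} of a segment is the sum of $\cl$ over its steps. For $z\in\cx_{P,Q}$, the cost of one period is $W(z)-c_1P-c_2Q\ge0$. Hence
\begin{equation}\label{Ecost}
\text{the excess of $z$ is at most the cost of one period of $z$.}
\end{equation}

If $P/Q$ is a convergent of $\alpha$ and $\eta=|Q\alpha-P|$, then
\begin{equation}\label{Econv}
\eta<1/Q,\qquad {\rm dist}(j\alpha,\Z)>\max\{\eta,1/(2Q)\}\quad\text{for }0<|j|<Q.
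\end{equation}
Given $P$ and $Q$, we write $\hat x=\tau_{-Q,P}\,x$, that is, $\hat x_k=x_{k-Q}+P$. A segment that starts from $x_{k-Q}$ at time $k-Q$ and ends at $\hat x_k$ at time $k$ defines an element of $\cx_{P,Q}$. The letters $c,C$ denote positive constants that do not depend on $Q$.

\section{Proof of Proposition \ref{Ptame}}

\begin{lemma}\label{Lvol}
Fix a generating function $h$, a $C^3$ map $\bV:\T\to\R^d$, integers $P,Q$ and $E>0$. For $t\in\R^d$, let $Z_t$ be the set $Z_\bV(P,Q,E)$ of the generating function $h+t\cdot\bV$. Then
$$\int_{\R^d}(\vol Z_t)^2\,dt\le C_d\,\big(QE\,\|\bV\|_\infty\big)^d,$$
where $C_d$ depends only on $d$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the convex hull of $S_\bV(\cx_{P,Q})$. Its volume is at most $(2Q\|\bV\|_\infty)^d$, and we may assume that it is positive. Put
$$A(t)=\min_{z\in\cx_{P,Q}}\big(W(z)+t\cdot S_\bV(z)\big),\qquad \Psi(\zeta)=\sup_t\big(A(t)-t\cdot\zeta\big).$$
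The function $\Psi$ is convex, and $\Psi\ge A(0)$. We have $\Psi(S_\bV(z))\le W(z)$, so $\Psi$ is finite on $\Omega$. The convex function $G_t(\zeta)=\Psi(\zeta)+t\cdot\zeta-A(t)$ is non-negative, and it is at most $E$ on $Z_t$.

Let $\nu_t$ be the probability on $\Omega$ with density $e^{-G_t/E}/N_t$, where $N_t$ is the normalizing constant. This density is at most $1/N_t$, and $N_t\ge e^{-1}\vol Z_t$. Let $m_t$ be the mean of $\nu_t$ and $\Gamma_t$ its covariance matrix, which is positive definite. By Chebyshev's inequality, the ellipsoid $\{\langle\Gamma_t^{-1}(\zeta-m_t),\zeta-m_t\rangle\le2d\}$ has $\nu_t$-measure at least $1/2$. Its volume is $C_d\sqrt{\det\Gamma_t}$. Therefore
$$(\vol Z_t)^2\le e^2N_t^2\le C_d'\det\Gamma_t.$$
The function
$$F(t)=-E\log\int_\Omega e^{-(\Psi(\zeta)+t\cdot\zeta)/E}\,d\zeta$$
is smooth, with $\nabla F(t)=m_t$ and $D^2F(t)=-\Gamma_t/E$. So $F$ is strictly concave, and $\nabla F$ is injective with values in $\overline\Omega$. The change of variables formula gives $\int\det\Gamma_t\,dt\le E^d\vol\Omega$.
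\end{proof}

We now fix $d$, $\bV$ and $R$; there are countably many choices. Constant terms only translate $Z_\bV$, so we assume that $\bV$ has zero mean. If its components are linearly dependent, then $\vol Z_\bV=0$. Otherwise we complete them to a basis of the trigonometric polynomials with zero mean and degree at most $n=\deg\bV$. In this basis, the part of degree at most $n$ of the series \eqref{Erandom} has a bounded density with compact support, and it is independent of the rest of the series. The volume of $Z_\bV(P,Q,E)$ is an upper semi-continuous function of the potential, so it is measurable. By Fubini's theorem and Lemma \ref{Lvol}, we have for $h+V$
$$\mathbb E\big[(\vol Z_\bV(P,Q,E))^2\big]\le C(QE)^d,$$
with $C$ independent of $P,Q,E$. Hence the series
$$\sum_{Q\ge1}\ \sum_{|P|\le RQ}\ \sum_{j\ge0}Q^{-2-d-\frac1{50}}\;2^{j(d-\frac1{50})}\,\big(\vol Z_\bV(P,Q,2^{-j})\big)^2$$
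has a finite expectation, and its terms are almost surely bounded. Since $Z_\bV$ increases with $E$, this is \eqref{Etame}. \qed

\section{Proof of the first point of Theorem \ref{Ttame}}\label{SS}

In this section $\alpha$ is irrational and $\cl$ calibrates $\cm_\alpha$.

\subsection{Passing from one minimizing orbit to another}
The next lemma spreads the passage between two ordered orbits over $N$ steps.

\begin{lemma}\label{Lramp}
Let $x\le y$ be in $\cm_\alpha$, let $k_1=k_0+N$ with $N\ge1$, and assume that $\sum_{k=k_0}^{k_1}(y_k-x_k)\le\beta\le4$. There are two segments $(z_k)$ and $(z'_k)$, $k_0\le k\le k_1$, lying between $x$ and $y$, such that $z$ goes from $x_{k_0}$ to $y_{k_1}$ and $z'$ goes from $y_{k_0}$ to $x_{k_1}$. The cost of each of them is at most
$$C\beta^2(N^{-3}+\beta),$$
where $C$ depends only on $h$ and $\alpha$.
\end{lemma}

We call these segments \emph{ramps}.

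\begin{proof}
We may assume that $x<y$. Put $m=(x+y)/2$ and $\delta=(y-x)/2>0$. Take numbers $t_k$ that increase from $t_{k_0}=-1$ to $t_{k_1}=1$, and put $z_k=m_k+t_k\delta_k$ and $z'_k=m_k-t_k\delta_k$. Both costs are non-negative, so it is enough to bound their sum. Since $x$ and $y$ are calibrated, and the terms in $c_1,c_2,u$ cancel, this sum is
$$\Delta=\sum_{k=k_0}^{k_1-1}\big[h(z_k,z_{k+1})+h(z'_k,z'_{k+1})-h(x_k,x_{k+1})-h(y_k,y_{k+1})\big].$$
We expand at $m$; the terms of order zero and one cancel. Let $b_k$ be the coefficients of $H_m$. Using
$$-2(t_kt_{k+1}-1)=(t_{k+1}-t_k)^2-(t_k^2-1)-(t_{k+1}^2-1),$$
we obtain
$$\Delta=\sum_{k=k_0}^{k_1-1}b_k\delta_k\delta_{k+1}(t_{k+1}-t_k)^2+\sum_{k_0<k<k_1}(t_k^2-1)\,\delta_k\,(H_m\delta)_k+O\Big(\sum_{k=k_0}^{k_1}\delta_k^3\Big).$$
Subtracting the Euler-Lagrange equations of $x=m-\delta$ and $y=m+\delta$ gives $(H_m\delta)_k=O(\delta_{k-1}^2+\delta_k^2+\delta_{k+1}^2)$. So the last two terms are $O(\beta^3)$.

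We choose $t_{k+1}-t_k=2(\delta_k\delta_{k+1})^{-1}/T$, where $T=\sum(\delta_k\delta_{k+1})^{-1}$. The first term is then at most $C/T$. By Jensen's inequality,
$$T\ge N^3\Big(\sum\sqrt{\delta_k\delta_{k+1}}\Big)^{-2}\ge N^3/\beta^2.\qedhere$$
\end{proof}

\subsection{Two independent pairs cannot exist}
We say that two pairs of configurations $x<y$ and $x'<y'$ are \emph{independent} if the open intervals
$$(x_k+j,\,y_k+j),\qquad(x'_k+j,\,y'_k+j),\qquad (k,j)\in\Z^2,$$
are pairwise disjoint.

If (S) fails at $\alpha$, then $\cm_\alpha$ contains two independent pairs. Indeed, by (F2) the recurrent set is then a Cantor set. Either it has two orbits of gaps, and we take their endpoints. Or some $z\in\cm_\alpha$ lies strictly between the two ends $x<y$ of a gap, and we take $x<z$ and $z<y$. So (S) follows from the next proposition.

\begin{proposition}\label{Ppairs}
If $h$ is tame and $\alpha$ is irrational, then $\cm_\alpha$ does not contain two independent pairs.
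\end{proposition}

\begin{proof}
Assume that $x<y$ and $x'<y'$ are independent. Let $I=(x_0,y_0)$ and $I'=(x_0',y_0')$, seen as arcs of $\T$. No $x_k$ belongs to $I\cup I'$. Since the numbers $k\alpha+j$ are dense, it follows that $\varphi(x_0)=\varphi(y_0)$.

\smallskip\noindent\emph{The observables.}
Let $\chi$ and $\tilde\chi$ be smooth functions with integral $1$, supported in $I$ and in $I'$ respectively. Let $U_1,U_2$ be periodic functions with derivatives
$$U_1'=\chi-\tilde\chi,\qquad U_2'=1-\tilde\chi.$$
Put $M=3\|U_2'\|_\infty+3$, and fix $\epsilon\in(0,1/6)$ such that $(1-3\epsilon)(1-\epsilon)-M\epsilon\ge1/2$. We choose trigonometric polynomials $V_1,V_2$ with rational coefficients such that $\|V_i'-U_i'\|_\infty\le\epsilon$, and we put $\bV=(V_1,V_2)$.

\smallskip\noindent\emph{The strip.}
Let $P/Q$ be a convergent of $\alpha$ with $Q$ large. Let $\sigma$ be the one of $\tau_{Q,-P}$ and $\tau_{-Q,P}$ that increases $\varphi(x_0)$; it increases it by $\eta=|Q\alpha-P|$. Put $x^-=\sigma^{-1}x$ and $x^+=\sigma^2x$. The four configurations $x,y,\hat x,\hat y$ lie between $x^-$ and $x^+$.

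The image under $\varphi$ of $J_k=(x_k^-,x_k^+)$ is contained in $[\varphi(x_k)-\eta,\varphi(x_k)+2\eta]$. By \eqref{Econv}, when $k$ runs over $Q$ consecutive integers, every point of $\T$ belongs to at most three of the arcs $J_k$. In particular
\begin{equation}\label{Esum}
\sum|J_k|\le3\qquad\text{over any $Q$ consecutive values of $k$.}
\end{equation}
The endpoints of $J_k$ are not in $I\cup I'$. So if $J_k$ meets $I$ or $I'$, it contains it, and this happens for at most six values of $k$ in $[Q/4,3Q/4]$. Hence $[Q/4,3Q/4]$ contains at least $Q/15$ consecutive integers $k$ such that
\begin{equation}\label{Efree}
U_1'=0\quad\text{and}\quad U_2'=1\quad\text{on }J_k.
\end{equation}
Let $N=\lfloor Q^{1/4}\rfloor$. Among these integers we take disjoint blocks $B_1<\dots<B_n$ of $N+1$ consecutive integers, with $n\ge Q^{3/4}/20$. We put $\beta_l=\sum_{k\in B_l}|J_k|$, so that $\sum\beta_l\le3$.

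\smallskip\noindent\emph{Closing $x$ and $y$.}
Fix a block $B_j$ and let $k_1$ be its last element. We define $X\in\cx_{P,Q}$ on $[k_1-Q,k_1]$ as follows: it coincides with $x$ until $B_j$, and on $B_j$ it is a ramp from $x$ to $\hat x$. We define $Y$ in the same way from $y$ and $\hat y$. By Lemma \ref{Lramp} and \eqref{Ecost}, their excesses are at most $C\beta_j^2(N^{-3}+\beta_j)$.

For $k\notin B_j$ we have $(X_k,Y_k)=(x_k,y_k)$. This interval meets $I\cup I'$ only for $k=0$, and then it equals $I$. Together with \eqref{Efree} this gives $S_{U_1}(Y)-S_{U_1}(X)=1$. By \eqref{Esum} we have $\sum|Y_k-X_k|\le3$ over one period. Hence
\begin{equation}\label{Eflip}
|S_{V_1}(Y)-S_{V_1}(X)-1|\le3\epsilon,\qquad|S_{V_2}(Y)-S_{V_2}(X)|\le M.
\end{equation}

\smallskip\noindent\emph{First case: $\beta_j\le Q^{-2}$ for some $j$.}
We close along this block. Then $X$ and $Y$ have excess at most $CQ^{-4}$. We apply \eqref{Etame} to $V_1$, with $d=1$, and use \eqref{Eflip}:
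$$1/2\le C\,Q^{1.51}\,Q^{-4\times0.49}=C\,Q^{-0.45}.$$
This is false for $Q$ large.

\smallskip\noindent\emph{Second case: $\beta_l>Q^{-2}$ for every $l$.}
The $\beta_l$ lie in $O(\log Q)$ dyadic intervals. So there is $\beta\in(Q^{-2},4]$ such that at least $cQ^{3/4}/\log Q$ of them belong to $(\beta/2,\beta]$. Since $\sum\beta_l\le3$, we have
\begin{equation}\label{Ebeta}
\beta\le C\,Q^{-3/4}\log Q.
\end{equation}
Let $B_i$ and $B_j$ be the first and the last of these blocks. We close $x$ and $y$ along $B_j$ as above.

We define two more elements $X^+$ and $X^-$ of $\cx_{P,Q}$ on $[k_1-Q,k_1]$. The configuration $X^\pm$ coincides with $x$ until $B_i$, is a ramp from $x$ to $x^\pm$ on $B_i$, coincides with $x^\pm$ between $B_i$ and $B_j$, and is a ramp from $x^\pm$ to $\hat x$ on $B_j$. By Lemma \ref{Lramp}, \eqref{Ecost} and \eqref{Ebeta}, the four configurations $X,Y,X^+,X^-$ have excess at most
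$$E=C\beta^2Q^{-3/4}\log Q,\qquad\text{and}\qquad Q^{-5}\le E\le1 .$$
We have $X^-\le X^+$, and on $[k_1-Q,k_1]$ these two configurations differ only at times where \eqref{Efree} holds. Let $m=\sum(X_k^+-X_k^-)$, the sum being over one period. Then
$$m\ge\sum_{i<l<j}\beta_l\ge c\,\beta\,Q^{3/4}/\log Q,$$
and
$$|S_{V_1}(X^+)-S_{V_1}(X^-)|\le\epsilon m,\qquad|S_{V_2}(X^+)-S_{V_2}(X^-)-m|\le\epsilon m.$$
By \eqref{Eflip} and the choice of $\epsilon$, the determinant of the two vectors $S_\bV(Y)-S_\bV(X)$ and $S_\bV(X^+)-S_\bV(X^-)$ is at least $m/2$. A planar convex set that contains two segments has area at least half the absolute value of their determinant. So $\vol Z_\bV(P,Q,E)\ge m/4$.

We apply \eqref{Etame} with $d=2$. Since $E^{-1/100}\le Q^{0.05}$, we get
$$c\,\beta\,Q^{3/4}/\log Q\le C\,Q^{2.06}E=C\,Q^{2.06}\,\beta^2\,Q^{-3/4}\log Q.$$
With \eqref{Ebeta}, this gives $1\le CQ^{-0.19}(\log Q)^3$, which is false for $Q$ large.
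\end{proof}

\section{Proof of the second point of Theorem \ref{Ttame}}

\subsection{Closing a bounded Jacobi field}
The following lemma will also be used for rational rotation numbers.

\begin{lemma}\label{Lclose}
Let $h$ be tame. Let $x$ be a calibrated configuration whose projection is not dense in $\T$, and let $v$ be a bounded Jacobi field along $x$ with $v_0\ne0$. There are only finitely many $Q$ for which one can find integers $P$ and $k_-<0<k_+$ such that $k_+-k_-<Q$ and
\begin{equation}\label{Esmall}
|\hat x_{k_+}-x_{k_+}|+|v_{k_-}|+|v_{k_+}|\le Q^{-60}.
\end{equation}
\end{lemma}

\begin{proof}
Choose a trigonometric polynomial $V$ with rational coefficients such that $V'\ge1$ on a neighbourhood of the closure of $\{x_k\}$ in $\T$. Assume that \eqref{Esmall} holds with $Q$ large. By (F1), the ratio $P/Q$ is bounded.

Put $g_k=|v_k|$ for $k_-<k<k_+$, and $g_k=0$ otherwise. Since $H_xv=0$ and $b_k>0$, we have $H_x|v|\le0$. Hence
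$$\langle g,H_xg\rangle\le C(|v_{k_-}|+|v_{k_+}|)\le CQ^{-60}.$$
For $0\le\delta\le Q^{-20}$, consider the segment $x+\delta g$ on $[k_+-Q,k_+]$. It has the same ends as the calibrated segment $x$, which is critical. So its cost is at most
$$\tfrac12\delta^2\langle g,H_xg\rangle+CQ\delta^3\le CQ^{-59}.$$
We replace its last point $x_{k_+}$ by $\hat x_{k_+}$. As $\cl$ is Lipschitz on bounded steps, this changes the cost by at most $CQ^{-60}$. We obtain $X^\delta\in\cx_{P,Q}$, with excess at most $CQ^{-59}$ by \eqref{Ecost}.

For $\delta=Q^{-20}$ we have $S_V(X^\delta)-S_V(X^0)\ge\delta|v_0|$. Then \eqref{Etame} gives $|v_0|\,Q^{-20}\le CQ^{1.51-59\times0.49}\le CQ^{-27}$, which bounds $Q$.
\end{proof}

\subsection{Proof of (H)}
Let $h$ be tame and let $\alpha$ be irrational, with $\lambda=\lambda(\alpha)>0$. Arnaud and Berger proved that an ergodic hyperbolic measure carried by an invariant Jordan curve of a $C^2$ surface diffeomorphism is periodic \cite{AB16}. So $\ca_\alpha$ is not a curve, and its projection is a proper closed subset of $\T$.

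Assume that $\ca_\alpha$ is not uniformly hyperbolic. By (F4), some $x\in\cm_\alpha$ has a bounded Jacobi field $v\ne0$. After a translation, $v_0\ne0$. We show that \eqref{Esmall} holds for all the convergents $P/Q$ with $Q$ large, which contradicts Lemma \ref{Lclose}. The orbit $x$ need not be typical for the invariant measure, but it passes close to typical orbits, and we use their hyperbolicity.

\smallskip\noindent\emph{A supersolution along typical orbits.}
For almost every $z\in\cm_\alpha$, the two Oseledets directions are the two Green bundles, and these are spanned by positive Jacobi fields (see \cite{Arn16}). The ratio of two consecutive terms of a positive Jacobi field is bounded above and below. So there are positive Jacobi fields $v^s,v^u$ along $z$ such that
$$v^s_k=e^{-\lambda k+o(k)},\qquad v^u_k=e^{\lambda k+o(k)}\qquad(k\to\pm\infty).$$
Put $r=v^u/v^s$. The Wronskian $b_k(v^u_{k+1}v^s_k-v^u_kv^s_{k+1})$ is a non-zero constant, so $|r_{k+1}/r_k-1|=e^{o(k)}$. Let $\psi(r)=r^{1/4}+r^{3/4}$ and $w=v^s\psi(r)$. Then $w_k=e^{\lambda|k|/2+o(k)}$, and the ratios $w_{k\pm1}/w_k$ are bounded. Write $b_k^+=b_k$ and $b_k^-=b_{k-1}$. The equations $H_zv^s=H_zv^u=0$ give
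$$(H_zw)_k=\sum_\pm b_k^\pm\,v^s_{k\pm1}\big[\psi(r_k)+\psi'(r_k)(r_{k\pm1}-r_k)-\psi(r_{k\pm1})\big].$$
Since $-\psi''(r)=\frac3{16}\psi(r)/r^2$, we deduce $(H_zw)_k\ge c\,(r_{k+1}/r_k-1)^2\,w_k$.

Put $K=200/\lambda$. By the above, there are a set $\cg$ of measure at least $0.99$ and a constant $c>0$ with the following property. For every $z\in\cg$ there is a positive sequence $w$, with $w_0=1$ and uniformly bounded consecutive ratios, such that
$$w_k\ge c\,e^{\lambda|k|/3},\qquad(H_zw)_k\ge c\,e^{-|k|/(4K)}\,w_k\qquad(k\in\Z).$$
Let $n=\lceil K\log Q\rceil$. Let $H'$ be any Jacobi operator whose coefficients differ from those of $H_z$ by $O(Q^{-1/2})$ for $|k|<n$. For $Q$ large,
$$(H'w)_k\ge(cQ^{-1/4}-CQ^{-1/2})\,w_k>0\qquad\text{for }|k|<n.$$
If $g\ge0$ and $(H'g)_k\le0$ for $|k|<n$, then $g/w$ cannot reach a positive maximum over $[-n,n]$ at an interior point. Hence
\begin{equation}\label{Evalley}
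g_0\le C\,Q^{-66}\max\{g_{-n},g_n\}.
\end{equation}

\smallskip\noindent\emph{The orbit $x$ meets typical orbits on both sides of $0$.}
For $\theta\in\R$, let $J(\theta)=\varphi^{-1}([\theta-2/Q,\theta+2/Q])$. The mean length of $J(\theta)$ over $\theta\in[0,1]$ is $4/Q$. So the set of $\theta\in\T$ such that $|J(\theta+j\alpha)|>Q^{-1/2}$ for some $|j|\le n$ has measure at most $4(2n+1)Q^{-1/2}$. For $Q$ large, the set
$$\Theta=\{\varphi(z_0);\ z\in\cg\text{ and }|J(\varphi(z_0)+j\alpha)|\le Q^{-1/2}\text{ for }|j|\le n\}\subset\T$$
therefore has measure at least $0.98$.

By \eqref{Econv}, the arcs of length $1/(2Q)$ centred at the points $\varphi(x_k)$, $1\le k\le Q/4$, are disjoint. Their total length is at least $1/9$, so one of them meets $\Theta$. We obtain $k_+\in[1,Q/4]$ and $z\in\cg$ as in the definition of $\Theta$ such that, after adding an integer to $z$, we have $|\varphi(x_{k_+})-\varphi(z_0)|\le1/Q$. Since $\eta<1/Q$, the three points $x_{k_++j}$, $\hat x_{k_++j}$ and $z_j$ belong to $J(\varphi(z_0)+j\alpha)$. So they are within $Q^{-1/2}$ of each other for $|j|\le n$.

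The sequence $\hat x-x$ is bounded and has constant sign. It is annihilated by the Jacobi operator $\int_0^1H_{x+t(\hat x-x)}\,dt$. The sequence $|v|$ is bounded and satisfies $H_x|v|\le0$. As $h$ is $C^3$, the estimate \eqref{Evalley} applies to both, with time shifted by $k_+$. It gives
$$|\hat x_{k_+}-x_{k_+}|+|v_{k_+}|\le CQ^{-66}.$$
The same argument gives $k_-\in[-Q/4,-1]$ with $|v_{k_-}|\le CQ^{-66}$. So \eqref{Esmall} holds for $Q$ large. This ends the proofs of Theorem \ref{Ttame} and of Theorem \ref{Tae}. \qed

\section{Proof of Theorem \ref{Tgen}}

We will cover the non-regular generating functions by countably many closed sets that contain no tame one. A limit of irrational rotation numbers may be rational, so we first have to describe the rational case.

\subsection{Rational rotation numbers}
The properties in the next proposition are known to be generic (see \cite{LeC88,Man96}). What we need is that they follow from tameness.

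\begin{proposition}\label{Prat}
Let $h$ be tame and let $p/q$ be irreducible. Up to translation, $\cm_{p/q}$ consists of one periodic configuration, one non-periodic element of $\cm^+_{p/q}$ and one non-periodic element of $\cm^-_{p/q}$. None of them has a non-zero bounded Jacobi field.
\end{proposition}

\begin{proof}
Let $z,z'$ be periodic minimal configurations that are not translates of each other. By (F3) they project onto disjoint finite subsets of $\T$. So $S_V(z)\ne S_V(z')$ for some trigonometric polynomial $V$ with rational coefficients. Both have excess $0$, and this contradicts \eqref{Etame} as $E\to0$.

Let $z$ be the periodic minimal configuration. Assume that the Hessian of $W$ at $z$ has a non-zero vector $v$ in its kernel. The points $z_0,\dots,z_{q-1}$ are distinct in $\T$, so we can choose $V$ with $\sum V'(z_k)v_k\ne0$. Then $z+\delta v$ has excess $O(\delta^3)$, and $|S_V(z+\delta v)-S_V(z)|\ge c\delta$. This contradicts \eqref{Etame} as $\delta\to0$. So the Hessian is positive definite, and the periodic orbit is hyperbolic \cite{MM83}.

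We now treat $\cm^+_{p/q}$; the case of $\cm^-_{p/q}$ is symmetric. By Lemma \ref{Lcal}, a single $\cl$ calibrates $\cm^+_{p/q}$. Let $x\in\cm^+_{p/q}$ be non-periodic. It converges exponentially fast to a periodic configuration $z^-$ as $k\to-\infty$, and to the upper neighbour $z^+$ of $z^-$ as $k\to+\infty$. There are integers $P,Q$ with $Pq-Qp=1$ and $Q$ arbitrarily large. For them $z^+=\tau_{-Q,P}\,z^-$ by (F3). Put $k_+=\lfloor Q/2\rfloor-1$. Then $x_{k_+}$ and $\hat x_{k_+}$ are both exponentially close to $z^+_{k_+}$, so
$$|\hat x_{k_+}-x_{k_+}|\le Ce^{-cQ}.$$
A bounded Jacobi field along $x$ decays exponentially at both ends, because the periodic orbit is hyperbolic. After a translation of $x$, Lemma \ref{Lclose} with $k_-=-k_+$ shows that such a field is zero.

Finally, let $y\in\cm^+_{p/q}$ be non-periodic and not a translate of $x$. After a translation, it is also heteroclinic from $z^-$ to $z^+$, and $\sum|y_k-x_k|<\infty$. As $\cm^+_{p/q}$ is totally ordered, the point $y_0\in\T$ is not in the closure of the set formed by the $x_k$, $k\in\Z$, and the $y_k$, $k\ne0$. Approximating a bump function at $y_0$ in the $C^1$ topology, we find a trigonometric polynomial $V$ with rational coefficients such that
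$$\sum_{k\in\Z}\big(V(y_k)-V(x_k)\big)\ge1.$$
Let $X,Y\in\cx_{P,Q}$ coincide with $x,y$ for $k_+-Q\le k<k_+$. By \eqref{Ecost} their excesses are at most $Ce^{-cQ}$, while $S_V(Y)-S_V(X)\ge1/2$ for $Q$ large. This contradicts \eqref{Etame}.
\end{proof}

\subsection{End of the proof}
We work in one of the spaces of Theorem \ref{Tgen}, which are Baire spaces. Given an element $h$ and a neighbourhood of it, we can choose the $\varepsilon_n$ so small that all the $h+V$ given by \eqref{Erandom} lie in this neighbourhood. By Proposition \ref{Ptame}, the tame generating functions are dense.

For $n\ge1$, let $\cb_n$ be the set of $h$ with the following property. For some $\alpha\in[-n,n]$, the set $\cm_\alpha$ contains two independent pairs $x<y$ and $x'<y'$ such that $y_0-x_0\ge1/n$, $y'_0-x'_0\ge1/n$, and any two translates of these four configurations are comparable.

Let $\cb_n'$ be the set of $h$ with the following property. For some $\alpha\in[-n,n]$, we have
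$$\max_{\ca_\alpha}\|Df^j\|\ge e^{j/n}\qquad\text{for all }j\ge1,$$
and some $x\in\cm_\alpha$ has a Jacobi field $v$ with $v_0=1$ and $\sup|v_k|\le2$.

In both definitions $\alpha$ may be rational. By (F1), the sets $\cb_n$ and $\cb'_n$ are closed. If (S) fails, then $h$ belongs to some $\cb_n$, as we saw in Section \ref{SS}. If (H) fails, then $h$ belongs to some $\cb_n'$, by (F4) and because $\max_{\ca_\alpha}\|Df^j\|\ge e^{j\lambda(\alpha)}$. It remains to see that a tame $h$ belongs to none of these sets.

Assume that $h\in\cb_n$ is tame. By Proposition \ref{Ppairs}, $\alpha=p/q$ is rational, and we use Proposition \ref{Prat}. An upward and a downward heteroclinic configuration have translates that cross. So the four configurations lie, say, in $\cm^+_{p/q}$. Between two distinct elements of $\cm^+_{p/q}$, possibly touching them, there is a pair $\zeta<\tau_{q,-p}\zeta$ with $\zeta$ heteroclinic. All these pairs are translates of each other. So some interval $(x_k+j,y_k+j)$ meets $(x_0',y_0')$, which contradicts independence.

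Assume that $h\in\cb'_n$ is tame. By Proposition \ref{Prat}, $\alpha$ is irrational. As $\ca_\alpha$ is uniquely ergodic, we have $\limsup\frac1j\log\max_{\ca_\alpha}\|Df^j\|\le\lambda(\alpha)$ by \cite{Fur97}. So $\lambda(\alpha)\ge1/n$, and the bounded Jacobi field contradicts (H). \qed

\section{Proof of Corollary \ref{Ccont} and Corollary \ref{Chs}}\label{Scor}

\subsection{Proof of Corollary \ref{Ccont}}
Let $\alpha_n\to\alpha$ with $\alpha$ irrational. By (F1), the sets $\ca_{\alpha_n}$ stay in a compact set, and each of their Hausdorff limits is a non-empty compact invariant subset of $\ca_\alpha$. By (S), the dynamics on $\ca_\alpha$ is minimal, so this limit is $\ca_\alpha$.

If the $\alpha_n$ are irrational, the interpolating graphs are uniformly Lipschitz. So they converge above the projection of $\ca_\alpha$. Every gap of this projection is a limit of gaps of the $\ca_{\alpha_n}$, so they also converge above the gaps. By equicontinuity the convergence is uniform. \qed

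\subsection{Proof of Corollary \ref{Chs}}
Choose a point $\xi$ in a gap of the projection of $\ca_\alpha$. To a configuration $z$ that avoids $\xi+\Z$ we associate the integers $n_k=\lfloor z_k-\xi\rfloor$ and the \emph{word} $(n_{k+1}-n_k)_{k\in\Z}$.

The word is a continuous function on $\ca_\alpha$, and it is injective. Indeed, assume that $x<y$ in $\cm_\alpha$ have the same $(n_k)$. Since the numbers $k\alpha+j$ are dense, $\varphi(x_0)=\varphi(y_0)$. So $x$ and $y$ are the ends of a gap. By (S) there is only one orbit of gaps, so some $(x_k,y_k)$ meets $\xi+\Z$, a contradiction. Hence $f_{|\ca_\alpha}$ is conjugate to the shift on the set $\Sigma$ of these words, which is the Sturmian shift of slope $\alpha$.

Let $\Sigma_N$ be the set of words all of whose factors of length $N$ occur in $\Sigma$. It is a subshift of finite type. It is transitive because $\Sigma$ is minimal, and it is infinite because it contains $\Sigma$. The $\Sigma_N$ decrease to $\Sigma$.

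Let $(n_k)$ be a sequence of integers whose word belongs to $\Sigma_N$. We say that $z$ is \emph{constrained minimal} for $(n_k)$ if $z_k\in[\xi+n_k,\xi+n_k+1]$ for all $k$, and if each segment of $z$ minimizes the action among the segments that have the same ends and satisfy the same constraints. Such configurations exist by compactness, and the property passes to the limit.

\begin{lemma}\label{Lcon}
If $(n_k)$ comes from $x\in\cm_\alpha$, then $x$ is the only constrained minimal configuration for $(n_k)$.
\end{lemma}

\begin{proof}
Let $z$ be constrained minimal, and let $\cl$ calibrate $\cm_\alpha$. We compare $z$ on $[-j,j]$ with the segment that has the same ends and coincides with $x$ in between:
\begin{equation}\label{Ecomp}
\sum_{k=-j}^{j-1}\cl(z_k,z_{k+1})\le\cl(z_{-j},x_{-j+1})+\cl(x_{j-1},z_j).
\end{equation}
The right-hand side is bounded, so $\cl(z_k,z_{k+1})\to0$ as $|k|\to\infty$. Let $(z',x')$ be a limit of translates of $(z,x)$ along times that tend to $\pm\infty$. Then $z'$ is calibrated and stays at a bounded distance from $x'$, so $z'\in\cm_\alpha$. Thus $z'$ avoids $\xi+\Z$ and has the same integers $n_k$ as $x'$, which gives $z'=x'$.

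We have shown that $z_k-x_k\to0$ as $|k|\to\infty$. So the right-hand side of \eqref{Ecomp} tends to $0$, and $z$ is calibrated. Then $z\in\cm_\alpha$, and $z=x$ as before.
\end{proof}

By Lemma \ref{Lcon} and compactness, the following holds for every $\epsilon>0$ when $N$ is large. Let $z$ be constrained minimal for a sequence whose word is in $\Sigma_N$. Then every pair $(z_k,z_{k+1})$ is $\epsilon$-close to such a pair of an element of $\cm_\alpha$. Moreover, two such configurations with the same $(n_k)$ are $\epsilon$-close at all times.

For $\epsilon$ small, $z$ does not touch the constraints, so it is the projection of an orbit. Let $\ch_N\subset\A$ be the union of these orbits, and let $\iota_N:\ch_N\to\Sigma_N$ send a point to its word. The sets $\ch_N$ are compact, invariant and decreasing, and their intersection is $\ca_\alpha$. The map $\iota_N$ is a semi-conjugacy onto $\Sigma_N$. Lemma \ref{Lcon} and the previous paragraph give the first point of the corollary.

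Assume that $\lambda(\alpha)>0$. By (H), $\ca_\alpha$ is uniformly hyperbolic. So the maximal invariant set in a small neighbourhood of $\ca_\alpha$ is hyperbolic, hence expansive. For $N$ large it contains $\ch_N$, and two orbits in the same fibre of $\iota_N$ stay closer than the expansivity constant. So $\iota_N$ is injective, and $\ch_N$ is a hyperbolic horseshoe. \qed

\appendix
\section{On calibrations}

The following lemma is a standard consequence of weak K.A.M. theory. We include its short proof.

\begin{lemma}\label{Lcal}
If $\alpha$ is irrational, there is a calibration for which every element of $\cm_\alpha$ is calibrated. The same holds for $\cm^+_{p/q}$, and for $\cm^-_{p/q}$, if the periodic elements of $\cm_{p/q}$ are translates of a single one.
\end{lemma}

\begin{proof}
We start with a remark. Let $x$ be calibrated, and let $z$ be minimal and asymptotic to $x$ at both ends. Then \eqref{Ecomp} holds and its right-hand side tends to $0$. So $z$ is calibrated.

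Let $\alpha$ be irrational. The invariant probability of $\ca_\alpha$ minimizes the average of $h(x,x')-c_1(x'-x)$ for some $c_1$, which is locally bounded in $\alpha$ \cite{MF94}. Let $c_2$ be the minimum. The discrete weak K.A.M. theorem (see \cite{Zav}) gives a periodic function $u$, with a Lipschitz constant that is locally bounded in $c_1$, such that $\cl\ge0$. The average of $\cl$ is zero, so the recurrent configurations are calibrated. By (F2) and the remark, so are all the elements of $\cm_\alpha$.

For $\cm^+_{p/q}$, take irrational numbers $\alpha_n\downarrow p/q$. After extracting a subsequence, their calibrations converge to a calibration $\cl$. Let $\xi$ be a real number through which no periodic element of $\cm_{p/q}$ passes. We can choose $x^n\in\cm_{\alpha_n}$ such that $x^n_0\le\xi<x^n_q-p$. Any limit $x$ of the $x^n$ is calibrated by $\cl$, belongs to $\cm^+_{p/q}$ and satisfies $x_0\le\xi\le x_q-p$. So $x$ is not periodic. Every non-periodic element of $\cm^+_{p/q}$ is asymptotic at both ends to a translate of $x$, and every periodic one is a limit of translates of $x$. Hence they are all calibrated. The case of $\cm^-_{p/q}$ is symmetric.
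\end{proof}

\end{document}
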